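\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\RE}{\mathrm{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\oB}{\overline{B}}
\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\SE}{\mathscr{E}}
\newcommand{\SH}{\mathscr{H}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
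\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Locally analytic vectors of trianguline Hecke eigenspaces for $\GL_3(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Hecke eigenspace in the completed cohomology of a definite unitary group in three variables is an admissible unitary representation of $\GL_3(\Qp)$. At a point of the eigenvariety of generic weight, its locally analytic vectors contain a principal series. For every $p$ and every such point with absolutely irreducible global residual representation, we prove that all six Weyl conjugates of this principal series occur as subquotients. For $\GL_2(\Qp)$ the corresponding statement is part of a conjecture of Emerton, proved by Colmez and by Liu, Xie and Zhang. We deduce that an ordinary mod $p$ eigenspace contains the constituents of all six principal series predicted by Breuil and Herzig, with no splitting or genericity condition at $p$.
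\end{abstract}

\tableofcontents

\section{Introduction}

Completed cohomology attaches Banach space representations of $\GL_n(\Qp)$ to global Galois representations. The $p$-adic Langlands programme asks how their structure reflects the local Galois representation at $p$. For $n=2$ the answer is known. Let $V$ be irreducible and trianguline with parameter $(\delta_1,\delta_2)$, and assume for simplicity that the weight of $\delta_1\delta_2^{-1}$ is not an integer. Emerton \cite{Em1} conjectured, and Colmez \cite{Co1} and Liu--Xie--Zhang \cite{LXZ} proved, that $\Pi(V)_\an$ is an extension of two locally analytic principal series, one for each ordering of $\delta_1,\delta_2$. Only the first ordering comes from a triangulation, and only the first principal series is detected by the Jacquet module of $\Pi(V)_\an$. In this paper we establish the same phenomenon for $\GL_3(\Qp)$.

Let $G=\GL_3(\Qp)$, let $\oB$ be its lower triangular Borel subgroup, and let $\epsilon(x)=x|x|$. For a triple $\delta=(\delta_1,\delta_2,\delta_3)$ of continuous characters of $\Qp^\times$, put
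\[
\Sigma(\delta)=\left(\Ind_{\oB}^G\,\delta_1\epsilon^{-1}\otimes\delta_2\otimes\delta_3\epsilon\right)_\an .
\]
The group $S_3$ permutes the entries of $\delta$. We call $\delta$ \emph{generic} if no $\delta_i\delta_j^{-1}$ with $i\neq j$ has integral weight.

Let $\tPi=\mathscr{C}^0(Y,L)$ be the space of $p$-adic automorphic forms on a definite unitary group in three variables, of infinite level at a place where the group is $G$ (see \S\ref{ss:eigen}). For a system $\lambda$ of Hecke eigenvalues, let $\Pi(\lambda)\subset\tPi$ be the eigenspace and $\rho_\lambda$ the global Galois representation. We call $\lambda$ \emph{non-Eisenstein} if the reduction of $\rho_\lambda$ is absolutely irreducible. For generic $\delta$, the representation $\Sigma(\delta)$ embeds in $\Pi(\lambda)_\an$ exactly when $(\lambda,\delta)$ defines a point of the eigenvariety. In that case $\rho_\lambda$ is trianguline at the chosen place \cite{KPX,Liu}.

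Breuil and Herzig \cite{BH1} expect the eigenspace attached to a generic ordinary representation to have one principal series constituent for each element of the Weyl group; the mod $p$ picture is developed in \cite{BHHMS}. Combining their expectation with Emerton's conjecture leads to the following statement.

\begin{conj}\label{conj:intro}
Let $\delta$ be generic. If $\Sigma(\delta)$ embeds in $\Pi(\lambda)_\an$, then $\Sigma(w\delta)$ is a subquotient of $\Pi(\lambda)_\an$ for every $w\in S_3$.
\end{conj}

Earlier results in this direction, due to Breuil--Herzig \cite{BH1,BH2} and Bergdall--Chojecki \cite{BC}, construct subrepresentations made of principal series at ordinary or crystalline points. In the ordinary case, starting from one triangulation, they reach the products of commuting simple reflections. For $\GL_3$ these are three of the six elements. At a generic crystalline point one can use all six refinements, but a general trianguline representation has a single triangulation. The remaining three principal series are then expected to lie above a supercuspidal constituent, so they cannot be reached by enlarging a subrepresentation one principal series at a time. Our main result is:

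\begin{thm}\label{thm:intro} $(\mathrm{Theorem}\ \ref{thm:main})$
Conjecture \ref{conj:intro} holds for every prime $p$ and every non-Eisenstein $\lambda$.
\end{thm}

\noindent There is no hypothesis on the slope of $\delta$, on the local residual representation, or on the smoothness of the Hecke algebra, and no patching is used. Taking $\delta$ unitary, we obtain the principal series predicted by Breuil and Herzig. Write $\hS(\delta)$ for the continuous induction with the same inducing character as $\Sigma(\delta)$. For a triple $\bar\delta$ of smooth $\overline{\mathbb F}_p^\times$-valued characters, write $\overline\Sigma(\bar\delta)$ for the analogous smooth induction.

\begin{thm}\label{thm:intro2} $(\mathrm{Theorems}\ \ref{thm:banach}\ \mathrm{and}\ \ref{thm:modp})$
\begin{enumerate}
\item[(i)] In the situation of Theorem \ref{thm:intro}, if $\delta$ is unitary, then $\hS(w\delta)$ is a subquotient of $\Pi(\lambda)$ for every $w\in S_3$.
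\item[(ii)] Let $\pi\subset\mathscr{C}^0(Y,\overline{\mathbb F}_p)$ be a non-Eisenstein Hecke eigenspace. If there is a nonzero map $\overline\Sigma(\bar\delta)\to\pi$, then for every $w\in S_3$ all irreducible subquotients of $\overline\Sigma(w\bar\delta)$ are subquotients of $\pi$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:intro} has two halves. For a simple reflection $s$, we construct a non-split extension of $\Sigma(s\delta)$ by $\Sigma(\delta)$. Since $\tPi_\an$ is injective under the Iwahori subgroup, a Riesz decomposition then produces a subrepresentation $\mathcal V(\delta)\subset\Pi(\lambda)_\an$ with
\begin{equation}\label{eq:V}
0\longrightarrow\Sigma(\delta)\longrightarrow\mathcal V(\delta)\longrightarrow\Sigma(s_1\delta)\oplus\Sigma(s_2\delta)\longrightarrow0 .
\end{equation}
This half adapts an idea of \cite{BH1,BH2} to non-integral weights.

The other three constituents come from duality. The eigenvariety has an involution $(\lambda,\delta)\mapsto(\check\lambda,\check\delta)$, where $\check\delta=(\delta_3^{-1},\delta_2^{-1},\delta_1^{-1})$, so $\Pi(\check\lambda)_\an$ contains $\mathcal V(\check\delta)$. Let $\RE^q$ denote the duality functors of Schneider and Teitelbaum. We show that $\RE^q((\Pi(\check\lambda)_\an)^*)=0$ for $q<6$. This gives an injection
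\begin{equation}\label{eq:inj}
\RE^6(\mathcal V(\check\delta)^*)\hookrightarrow\RE^6((\Pi(\check\lambda)_\an)^*).
\end{equation}
The source is built from the duals of the three missing principal series. By the self-duality of $\tPi^*$, the target is a Koszul cohomology module of Hecke operators, and all its simple subquotients occur in $(\Pi(\lambda)_\an)^*$. Nothing needs to be known about the middle of $\Pi(\lambda)_\an$.

The use of a dimension bound to obtain self-duality comes from Gee--Newton \cite{GN}, Hu--Wang \cite{HW} and \cite{BHHMS}. The last two papers use it to find the second principal series in mod $p$ eigenspaces for $\GL_2$ over unramified fields. Our dimension bound rests on the infinitesimal characters of Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{DPS1,DPS2} and on the method of symbols of Casimir elements. Sorgdrager \cite{So} introduced that method for $\GL_2$ and indicated that it should work for $\GL_3$.

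The paper is arranged as follows. In \S2 we collect facts about duality and principal series. The non-split extensions are constructed in \S3, and the dimension bound is proved in \S4. In \S5 we introduce the global objects and their self-duality. We construct $\mathcal V(\delta)$ in \S6.1, identify the target of (\ref{eq:inj}) in \S6.2, and prove the two theorems in \S6.3 and \S6.4.

Our result falls short of a full Jordan--H\"older series, which \cite{Co1,LXZ} obtain for $\GL_2(\Qp)$. We do not compute the multiplicities of the six principal series or describe the other constituents. For $n\geq4$ the two constructions above would not exhaust the Weyl group.

\section*{Notation and conventions}

The coefficient field $L$ is a finite extension of $\Qp$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. We normalize $v_p(p)=1$. The weight of a character of $\Qp^\times$ is its derivative at $1$.

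Let $B=TN$ and $\oB=T\overline N$ be the upper and lower triangular subgroups of $G$, and put $N_0=N(\Zp)$. Let $I\subset\GL_3(\Zp)$ be the group of matrices that are upper triangular modulo $p$. Put $K=1+p^3\mathrm{M}_3(\Zp)$, a uniform pro-$p$ group. Gothic letters $\mathfrak g,\mathfrak t,\mathfrak n$ denote Lie algebras, and $Z(\mathfrak g)$ is the centre of $U(\mathfrak g)$. We regard triples of characters as characters of $T$ and put $\theta=(\epsilon^{-1},1,\epsilon)$, so that $\Sigma(\delta)$ is induced from $\delta\theta$. Induction is unnormalized, and $G$ acts by right translation. We write $s_i$ for the transposition $(i,i+1)$ and for its permutation matrix.

Subrepresentations are closed, maps between topological representations are continuous, and $V^*$ is the continuous dual of $V$.

\section{Preliminaries on locally analytic representations}

\subsection{Distribution algebras and duality}

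Put $\Lambda=\OO[[K]]$ and $\Lambda_L=\Lambda[1/p]$. Let $D=D(K)$ and $D(G)$ be the algebras of locally analytic distributions, and let $\mathscr D(G)$ be the dual of the space of compactly supported locally analytic functions on $G$. For a coadmissible $D(G)$-module $\mathcal P$, set
\[
\RE^q(\mathcal P)=\Ext^q_{D(G)}(\mathcal P,\mathscr D(G)).
\]
We turn right modules into left modules by $g\mapsto g^{-1}$. We say that $\mathcal P$ has \emph{codimension $\geq6$} if $\RE^q(\mathcal P)=0$ for $q<6$. The following results are due to Schneider and Teitelbaum.

\begin{prop}\label{prop:ST} $($\cite[\S\S5, 7, 8]{ST1}, \cite[\S\S2, 4, 6]{ST2}$)$
\begin{enumerate}
\item[(i)] The map $\Lambda_L\to D$ is faithfully flat. For an admissible Banach representation $\Pi$ one has $(\Pi_\an)^*=D\otimes_{\Lambda_L}\Pi^*$.
\item[(ii)] The $D(G)$-module $\RE^q(\mathcal P)$ is coadmissible, and its restriction to $D$ is $\Ext^q_D(\mathcal P,D)$.
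\item[(iii)] Coadmissible modules of codimension $\geq6$ are stable under subquotients and extensions.
\item[(iv)] One has $\RE^6(\Sigma(\delta)^*)\cong\Sigma(\delta^{-1})^*$, and $\RE^q(\Sigma(\delta)^*)=0$ for $q\neq6$.
\end{enumerate}
\end{prop}

\noindent In (iv), the degree is $\dim\oB=6$, and duality replaces an inducing character $\chi$ by $\chi^{-1}\theta^2$. This is the reason for the twist by $\theta$.

We also need explicit completions of $D$. Let $e_{ij}$ be the matrix units, and put $X_{ij}=p^3e_{ij}\in\mathfrak g$ and $b_{ij}=[\exp X_{ij}]-1\in\Lambda$. Elements of $D$ have unique expansions $\sum c_\alpha b^\alpha$ in ordered monomials, and $X_{ij}=\log(1+b_{ij})$ in $D$. For rational $0<a<1$, let $D_a$ be the completion of $D$ for
\[
v_a\Big(\sum c_\alpha b^\alpha\Big)=\inf_\alpha\,\big(v_p(c_\alpha)+a|\alpha|\big).
\]
By \cite[Theorem 4.5]{ST1}, $\gr D_a$ is the commutative ring $k[y^{\pm1}][\xi_{ij}]$, where $y$ and $\xi_{ij}$ are the symbols of $\varpi$ and $b_{ij}$. The graded ring of $\overline\Lambda=k[[K]]$ for the powers of its maximal ideal is $k[\xi_{ij}]$.

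\subsection{Locally analytic principal series}

Let $1_{N_0}\in\Sigma(\delta)$ be the function that is supported on $\oB N_0$ and equals $1$ on $N_0$.

\begin{prop}\label{prop:irred}
If $\delta$ is generic, the six representations $\Sigma(w\delta)$ are topologically irreducible and pairwise non-isomorphic.
\end{prop}

\begin{proof}
The corresponding Verma modules are simple, which implies irreducibility by the main theorem of \cite{OS}. A nonzero vector of $\Sigma(\delta)$ killed by $\mathfrak n$, such as $1_{N_0}$, restricts to a nonzero locally constant function on $N$, because $\oB N$ is dense in $G$. On such a function $\mathfrak t$ acts by the derivative of $\delta\theta$. So $\Sigma(\delta)$ determines the ordered triple of weights of $\delta$, and these weights are distinct.
\end{proof}

\subsection{Operators $U_t$}\label{ss:U}

Fix a character $\eta$ of $T$. Let $A\subset\Sigma(\eta)$ be the space of functions supported on $\oB I=\oB N_0$. By restriction, it is the space of locally analytic functions on $N_0$. Let $A_h\subset A$ be the Banach space of functions that are analytic, in the matrix entries, on each congruence class modulo $p^h$. We take $h$ large enough that $A_h$ is stable under $I$.

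Let $T^+$ be the monoid of $t\in T$ with $tN_0t^{-1}\subset N_0$. It is generated by $T(\Zp)$ and
\[
t_1=\mathrm{diag}(p,1,1),\qquad t_2=\mathrm{diag}(p,p,1),\qquad t_3^{\pm1}=\mathrm{diag}(p,p,p)^{\pm1}.
\]
Put $t_0=t_1t_2$. For $t\in T^+$, every $f\in A$ is uniquely a sum $\sum_n nt\cdot f_n$ with $f_n\in A$, where $n$ runs over representatives of $N_0/tN_0t^{-1}=I/(I\cap tIt^{-1})$. If $f\in A_h$, then all $f_n$ lie in $A_h$. For $t=t_0$ this holds even when $f\in A_{h+1}$.

For a locally analytic representation $V$ of $G$, we define an operator $U_t$ on $\Hom_I(A_h,V)$ by
\[
(U_tj)(f)=\sum_n nt\cdot j(f_n).
\]
Then $U_tU_{t'}=U_{tt'}$, and $U_{t_0}$ factors through $\Hom_I(A_{h+1},V)$. The inclusion $A_h\to\Sigma(\eta)$ is fixed by all $U_t$. The next lemma is a form of the presentation of principal series found by Kohlhaase and Schraen \cite{KS}.

\begin{lem}\label{lem:frob}
Every $j\in\Hom_I(A_h,V)$ fixed by $U_{t_1},U_{t_2},U_{t_3}$ extends to a $G$-map $\Sigma(\eta)\to V$.
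\end{lem}

\begin{proof}
The maps $U_{t_0}^mj$ are defined on $A_{h+m}$ and are compatible. They extend $j$ to a continuous $I$-map $A\to V$ fixed by the $U_{t_i}$. Hence $j(tf)=tj(f)$ for all $t\in T^+$ and $f\in A$.

We claim that $j(gf)=gj(f)$ whenever $g\in G$ and both $f$ and $gf$ lie in $A$. By compactness it suffices to treat $f$ supported in a small neighbourhood of one point of $\oB\backslash G$. Translating $f$ and $gf$ by elements of $N_0$, we may assume that this point is $\oB$ and that $g=t\bar n\in\oB$. Choose $m$ such that $t_0^{-m}\bar nt_0^m\in I$ and $tt_0^m\in T^+$. If the support is small enough, then $f=t_0^mf_0$ with $f_0\in A$. Thus
\[
j(gf)=j\big(tt_0^m\cdot t_0^{-m}\bar nt_0^m\cdot f_0\big)=gt_0^m\,j(f_0)=gj(f).
\]

By the claim, the maps $gA\to V$, $gf\mapsto gj(f)$, agree on overlaps. The translates of $\oB N_0$ cover $G$, so these maps glue, along any sufficiently fine finite partition of $\oB\backslash G$, to a continuous $G$-map.
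\end{proof}

\section{Extensions of principal series}

In this section $\delta$ is generic, $s=s_i$ is a simple reflection, and $\eta=s\delta$. We construct a non-split extension of $\Sigma(\eta)$ by $\Sigma(\delta)$. Such extensions are known for $\GL_2(\Qp)$; see \cite{Ko,Co1,Co2}. We give a direct construction, which makes the non-splitting for $\GL_3(\Qp)$ easy to see.

\subsection{A regularized integral}

Put $\gamma=\eta_i\eta_{i+1}^{-1}\epsilon^{-1}$. Choose $\tau\in p\Zp^\times$ such that $r=(\epsilon\gamma)(\tau)^{-1}$ satisfies
\[
r\tau^n\neq1\qquad\text{for all }n\geq0.
\]
This is possible because at most one $n$ has $|r\tau^n|=1$, and for that $n$ the character $x^n(\epsilon\gamma)^{-1}$ has nonzero weight.

Let $\mathcal F$ be the space of locally analytic functions $\Phi$ on $\Qp^2\setminus\{0\}$ such that
\[
\Phi(\tau x,\tau z)=\tau\gamma(\tau)\Phi(x,z).
\]
It is the space of locally analytic functions on the compact set $\Zp^2\setminus p\Zp^2$, so it is of compact type. Let $\partial=\partial/\partial x$, and let $\mathcal F_0\subset\mathcal F$ be the kernel of $\partial$.

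An element $\Phi\in\mathcal F_0$ is locally constant in $x$. We can therefore integrate it in $x$ over compact open sets, using the $\mathbb Q$-valued Haar measure for which $\Zp$ has volume $1$. The function $u\mapsto\int_{\Zp^\times}\Phi(x,u)\,dx$ is analytic near $0$; let $\sum c_nu^n$ be its expansion. By homogeneity, for $m\gg0$,
\begin{equation}\label{eq:annulus}
\int_{\tau^{-m}\Zp^\times}\Phi(x,1)\,dx=\sum_{n\geq0}c_n(r\tau^n)^m .
\end{equation}
Hence the number
\[
\Int(\Phi)=\int_{\tau^{1-m}\Zp}\Phi(x,1)\,dx+\sum_{n\geq0}c_n\frac{(r\tau^n)^m}{1-r\tau^n}
\]
does not depend on $m\gg0$. One value of $m$ serves for all $\Phi$ with a given radius of analyticity, so $\Int$ is a continuous linear form on $\mathcal F_0$.

\begin{lem}\label{lem:int}
Let $a\in\Qp^\times$ and $b\in\Qp$. Replacing $\Phi\in\mathcal F_0$ by $\Phi(ax+bz,z)$ multiplies $\Int(\Phi)$ by $|a|^{-1}$.
\end{lem}

\begin{proof}
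The integrals (\ref{eq:annulus}) for $m\gg0$ determine the $c_n$. So $\Int(\Phi)$ depends only on the integrals of $\Phi(x,1)$ over large discs centred at $0$. These are unchanged if $a\in\Zp^\times$. If $a=\tau$ and $b=0$, their sequence is shifted by one step and multiplied by $|\tau|^{-1}$, and we conclude because $\Int$ is independent of $m$.
\end{proof}

\subsection{Construction of the extension}

\begin{prop}\label{prop:ext}
There is an exact sequence of locally analytic representations of $G$ on spaces of compact type
\[
0\longrightarrow\Sigma(\delta)\longrightarrow\SE\longrightarrow\Sigma(s\delta)\longrightarrow0
\]
such that $\Hom_G(\Sigma(s\delta),\SE)=0$.
\end{prop}

\begin{proof}
Let $V$ be the space of locally analytic functions on $\Qp^2\setminus\{0\}$ that are homogeneous under $\Qp^\times$ with character $\gamma$. Put $\bar u(x)=1+xe_{i+1,i}$, and let $\alpha$ be the $i$-th simple root. Restricting functions to the block $\GL_2(\Qp)\subset G$ attached to $\alpha$ gives a continuous map
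\[
\res:\Sigma(\eta)\to V,\qquad\res(f)(x,1)=f(s\bar u(x)).
\]
This map is $\oB$-equivariant if $t\bar n\in\oB$ acts on $V$ by
\[
(t\bar n\cdot\phi)(x,z)=(\eta\theta)(sts)\,\phi(\alpha(t)x+\bar n_{i+1,i}z,\,z).
\]
Let $\oB$ act on $\mathcal F$ by the same formula multiplied by $\alpha(t)^{-1}$. Then $\mathcal F_1=\{\Phi\in\mathcal F:\partial\Phi\in V\}$ is a closed subrepresentation, and $\partial:\mathcal F_1\to V$ is equivariant with kernel $\mathcal F_0$. It is surjective: take a primitive in $x$ locally on $\Zp^2\setminus p\Zp^2$ and extend it by homogeneity under $\tau$. By Lemma \ref{lem:int}, $\Int$ is an equivariant map from $\mathcal F_0$ to the character
\[
t\mapsto(\eta\theta)(sts)\,\epsilon(\alpha(t))^{-1}=(\delta\theta)(t).
\]

The vector $f_0=s\cdot1_{N_0}\in\Sigma(\eta)$ is fixed by $\bar u(1)$, and $\res(f_0)(x,1)=1_{\Zp}(x)$. If $\partial\Phi=\res(f_0)$, then $\Phi(x,1)-x1_{\Zp}(x)$ is locally constant. So $\Phi(x+1,1)-\Phi(x,1)$ has integral $1$ over every disc containing $\Zp$, and
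\begin{equation}\label{eq:nonsplit}
\Int\big(\bar u(1)\Phi-\Phi\big)=1 .
\end{equation}
In particular $\Int\neq0$, and $W=\mathcal F_1/\ker(\Int)$ is an extension of $V$ by $\delta\theta$.

This extension splits as a sequence of topological vector spaces, so its locally analytic induction
\[
0\longrightarrow\Sigma(\delta)\longrightarrow(\Ind_{\oB}^GW)_\an\longrightarrow(\Ind_{\oB}^GV)_\an\longrightarrow0
\]
is exact. We define $\SE$ as its pullback along the map $\Sigma(\eta)\to(\Ind_{\oB}^GV)_\an$ adjoint to $\res$. By Proposition \ref{prop:irred}, a nonzero $G$-map $\Sigma(\eta)\to\SE$ would give a splitting of $\SE$. Evaluation at $1$ would then give a $\oB$-map $\Sigma(\eta)\to W$ lifting $\res$. The image of $f_0$ would be fixed by $\bar u(1)$, which contradicts (\ref{eq:nonsplit}).
\end{proof}

\section{Banach representations with an infinitesimal character}

\subsection{Pencils of nilpotent matrices}

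For $\xi\in\mathrm M_3(\bar k)$, let $\xi'$ be the matrix obtained by raising each entry to the $p$-th power. It has the same rank as $\xi$.

\begin{lem}\label{lem:pencil}
The closed set $Z=\{\xi:\xi+t\xi'\text{ is nilpotent for all }t\in\bar k\}$ has dimension at most $3$.
\end{lem}

\begin{proof}
For $\xi\in Z$, every linear combination of $\xi$ and $\xi'$ is nilpotent. We divide $Z$ into three constructible parts.

\emph{(a) $\xi$ has rank $\leq1$.} The nilpotent matrices of rank $\leq1$ form an irreducible variety of dimension $4$. On $Z$ we have $\tr(\xi\xi')=0$, as one sees from the term linear in $t$ in the second coefficient of the characteristic polynomial of $\xi+t\xi'$. For the nilpotent block $\xi=\left(\begin{smallmatrix}c&-c^2\\1&-c\end{smallmatrix}\right)$ we have $\tr(\xi\xi')=-(c-c^p)^2$, which is not identically zero. So this part has dimension at most $3$.

\emph{(b) $\xi$ has rank $2$, and some nontrivial combination $a\xi+b\xi'$ has rank $\leq1$.} Then $b\neq0$. Write the combination as $v\ell$, with a vector $v$ and a linear form $\ell$. We have
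\[
z^3=\det(z-\xi-tv\ell)=z^3\Big(1-t\sum_{j\geq0}\ell(\xi^jv)z^{-j-1}\Big).
\]
So $\ell$ vanishes on the span of the $\xi^jv$, which is one of the spaces $\ker\xi^m$. Therefore $v\ell$, and hence $\xi'$, preserves the flag $(\ker\xi^m)_m$. The only full flag preserved by $\xi'$ is the Frobenius image of this flag, so the flag is defined over $\mathbb F_p$. Thus $\xi$ lies in one of finitely many linear spaces of dimension $3$.

\emph{(c) All nontrivial combinations $Q=a\xi+b\xi'$ have rank $2$.} The set $Z$ is defined by the identity $\det(z-\xi-t\xi')=z^3$. The map $\xi\mapsto\xi'$ has zero differential, and the adjugate of $z-Q$ is $z^2+zQ+Q^2$. Hence the tangent space of $Z$ at $\xi$ lies in the kernel of
\begin{equation}\label{eq:tangent}
\mathrm M_3(\bar k)\longrightarrow H^0\big(\mathbb P^1,\mathscr O\oplus\mathscr O(1)\oplus\mathscr O(2)\big),\qquad
\dot\xi\longmapsto\big(\tr(\dot\xi),\tr(Q\dot\xi),\tr(Q^2\dot\xi)\big),
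\end{equation}
where $(a:b)$ is the coordinate on $\mathbb P^1$. The target has dimension $6$, so it suffices to show that (\ref{eq:tangent}) is surjective.

At every point of $\mathbb P^1$, the matrices $1,Q,Q^2$ form a basis of the centralizer of $Q$. We therefore have an exact sequence of vector bundles
\[
0\longrightarrow\mathscr O\oplus\mathscr O(-1)\oplus\mathscr O(-2)\longrightarrow\mathscr O^{9}\longrightarrow\mathscr I\longrightarrow0,
\]
where $\mathscr I\subset\mathscr O(1)^9$ is the image of $\mathrm{ad}\,Q$. The bundle $\mathscr I$ is a sum of line bundles of degree $\leq1$, so $H^1(\mathbb P^1,\mathscr I^\vee)=0$. Dualizing the sequence and taking global sections shows that (\ref{eq:tangent}) is surjective.
\end{proof}

\subsection{A bound for the codimension}

The proof of the next proposition follows the method of \cite{So}.

\begin{prop}\label{prop:codim}
Let $\Pi$ be an admissible Banach representation of $G$. If $Z(\mathfrak g)$ acts on $\Pi_\an$ by a character, then $\Ext^q_{\Lambda_L}(\Pi^*,\Lambda_L)=0$ for $q<6$. Equivalently, $(\Pi_\an)^*$ has codimension $\geq6$.
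\end{prop}

\begin{proof}
The equivalence follows from Proposition \ref{prop:ST}(i) and (ii). Filter $\Pi^*$ by $\Lambda_L$-submodules with cyclic quotients. By flatness, we are reduced to a module $(\Lambda/J)[1/p]$, where $J$ is a left ideal such that $\Lambda/J$ is $\varpi$-torsion free and $Z(\mathfrak g)$ acts on $D/DJ$ by a character $\zeta$. Let $\overline J$ be the image of $J$ in $\overline\Lambda$, and let $\ord$ be the order function on $\overline\Lambda$.

\emph{Step 1: for small $a$, the symbol in $\gr D_a$ of every nonzero element of $DJ$ lies in $(\gr\overline J)[y^{\pm1}]$.}

Choose $u_1,\dots,u_m\in J$ such that the symbols of their nonzero reductions $\bar u_i$ generate $\gr\overline J$. Assume that $a\,\ord(\bar u_i)<v_p(\varpi)$ for all $i$. Then $v_a(u_i)=a\,\ord(\bar u_i)$, and $u_i$ has the same symbol as $\bar u_i$.

Let $u\in J$. We can write $\bar u=\sum\bar c_i\bar u_i$ with $\ord(\bar c_i)+\ord(\bar u_i)\geq\ord(\bar u)$. Lift the $\bar c_i$ to $c_i\in\Lambda$ without introducing new monomials. Then
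\[
v_a(c_iu_i)\geq a\,\ord(\bar u)\geq v_a(u).
\]
Since $\Lambda/J$ is torsion free, $u-\sum c_iu_i=\varpi u'$ with $u'\in J$, and $v_a(\varpi u')\geq v_a(u)$. Repeating this with $u'$ and passing to the $\varpi$-adic limit, we obtain $u=\sum d_iu_i$ with $v_a(d_iu_i)\geq v_a(u)$ for all $i$. This proves the assertion for $J$. It follows for $DJ$, in which $J[1/p]$ is $v_a$-dense.

\emph{Step 2: the zero set of $\gr\overline J$ lies in $Z$.}

Take $a=1/(p^n(p-1))$ with $n$ large. The function $j\mapsto aj-v_p(j)$ on positive integers attains its minimum $\frac1{p-1}-n$ exactly at $j=p^n$ and $j=p^{n+1}$. Let $t\in k[y^{\pm1}]$ be the symbol of $1/p$. Then $X_{ij}=\log(1+b_{ij})$ has symbol
\[
t^n\big(\xi_{ij}^{p^n}+t\,\xi_{ij}^{p^{n+1}}\big).
\]

For $l=1,2,3$, let $P_l$ be the coefficient of degree $l$ in the characteristic polynomial of a $3\times3$ matrix. By symmetrization there is $z_l\in Z(\mathfrak g)$ which equals the ordered polynomial $P_l((X_{ij}))$ up to terms of degree $<l$ in the $X_{ij}$. The coefficients of those terms do not depend on $n$, whereas $v_a(X_{ij})\to-\infty$ as $n\to\infty$. So for $n$ large the symbol of $z_l-\zeta(z_l)\in DJ$ is the nonzero element
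\[
t^{nl}P_l\big((\xi_{ij}^{p^n}+t\,\xi_{ij}^{p^{n+1}})\big).
\]
By Step 1, its coefficients as a polynomial in $t$ lie in $\gr\overline J$. These coefficients are the $p^n$-th powers of those of $P_l(\xi+t\xi')$, which define $Z$.

\emph{Step 3: conclusion.}

By Lemma \ref{lem:pencil}, the ideal $\gr\overline J\subset k[\xi_{ij}]$ has height at least $9-3=6$. So $\Ext^q(k[\xi_{ij}]/\gr\overline J,\,k[\xi_{ij}])=0$ for $q<6$. A filtered free resolution then gives $\Ext^q_{\overline\Lambda}(\overline\Lambda/\overline J,\overline\Lambda)=0$ for $q<6$. This group contains $\Ext^q_\Lambda(\Lambda/J,\Lambda)/\varpi$, and Nakayama's lemma finishes the proof.
\end{proof}

\section{$p$-adic automorphic forms on $\mathrm U(3)$}

\subsection{Hecke eigenspaces}\label{ss:eigen}

Let $F$ be a CM field with maximal totally real subfield $F^+$. Let $\mathbf U$ be the unitary group of a totally definite Hermitian space of dimension $3$ over $F$. Let $v\mid p$ be a place of $F^+$ that splits in $F$ and has $F_v^+=\Qp$. The choice of a place of $F$ above $v$ identifies $\mathbf U(F_v^+)$ with $G$. Fix a compact open subgroup $K^v=\prod_{u\neq v}K_u$ of $\mathbf U(\mathbb A_{F^+}^{\infty,v})$, one of whose factors is torsion free, and set
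\[
Y=\mathbf U(F^+)\backslash\mathbf U(\mathbb A_{F^+}^\infty)/K^v,\qquad\tPi=\mathscr C^0(Y,L),\qquad M=\tPi^*=\OO[[Y]][1/p].
\]
Every compact open subgroup of $G$ acts freely on $Y$ with finitely many orbits. In particular $\OO[[Y]]$ is finite free over $\Lambda$.

Let $\TT^{\mathrm{abs}}$ be the tensor product over $\OO$ of the spherical Hecke algebras at the places $u\nmid p$ that split in $F$ and lie outside a fixed finite set containing the places where $K_u$ is not hyperspecial. It acts on $\tPi$, commuting with $G$, and on $M$ by transposition. For a homomorphism $\lambda:\TT^{\mathrm{abs}}\to\OO$, the eigenspace $\Pi(\lambda)$ has dual $M/(\ker\lambda)M$.

The closure $\TT$ of the image of $\TT^{\mathrm{abs}}$ in $\mathrm{End}_\Lambda(\OO[[Y]])$ is a finite product of local rings $\TT_\fm$. After extension of scalars, the locally algebraic vectors of $\tPi$ form a direct sum of $\TT^{\mathrm{abs}}$-eigenspaces of the form $\pi_v\otimes V$, where $\pi$ is automorphic and $V$ is irreducible algebraic. Each $\pi$ has an associated Galois representation, whose Hodge--Tate weights above $v$ are given by the infinitesimal character of $V$ \cite{Ro,CH}. If $\fm$ is non-Eisenstein, these representations glue to a continuous representation $\mathrm{Gal}(\overline F/F)\to\GL_3(\TT_\fm)$. The ring $\TT_\fm$ is then a quotient of a universal deformation ring, hence Noetherian. We write $\mathfrak X_\fm$ for the rigid generic fibre of $\mathrm{Spf}\,\TT_\fm$.

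The following result is due to Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS1}. We recall their argument in the present setting.

\begin{prop}\label{prop:inf}
If $\lambda$ is non-Eisenstein, then $Z(\mathfrak g)$ acts on $\Pi(\lambda)_\an$ by a character.
\end{prop}

\begin{proof}
Let $\fm$ be the reduction of $\lambda$. The Sen polynomial above $v$ has coefficients in $\mathscr O(\mathfrak X_\fm)$ \cite{Sen}. By the Harish-Chandra isomorphism it defines a homomorphism $\zeta:Z(\mathfrak g)\to\mathscr O(\mathfrak X_\fm)$ which specializes, at each automorphic point, to the infinitesimal character of $V$.

The $\Lambda$-module $\OO[[Y]]_\fm$ is finite free, and some power of $\fm$ acts on it by matrices with entries in the maximal ideal of $\Lambda$. So for each $a$ a further power acts by matrices with $v_a\geq1$. Hence the action of $\TT_\fm$ on $D_a\otimes M_\fm$ extends continuously to $\mathscr O(\mathfrak X_\fm)$, compatibly in $a$. Thus $\mathscr O(\mathfrak X_\fm)$ acts on $(\tPi_\fm)_\an$.

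For $z\in Z(\mathfrak g)$, the continuous operator $z-\zeta(z)$ kills the locally algebraic vectors. These are dense, because polynomials are dense in the space of locally analytic functions on $K$. So $z=\zeta(z)$ on $(\tPi_\fm)_\an$, and we specialize at $\lambda$.
\end{proof}

\subsection{Self-duality}

Let $\phi\mapsto\check\phi$ be the involution of $\TT^{\mathrm{abs}}$ sending $[K_ugK_u]$ to $[K_ug^{-1}K_u]$, and put $\check\lambda(\phi)=\lambda(\check\phi)$.

\begin{lem}\label{lem:selfdual}
There is a $\Lambda$-isomorphism $\OO[[Y]]\cong\Hom_\Lambda(\OO[[Y]],\Lambda)$ under which $\phi$ corresponds to the transpose of $\check\phi$. The induced isomorphism $D\otimes M\cong\RE^0(D\otimes M)$ is $G$-equivariant.
\end{lem}

\begin{proof}
For $y,y'\in Y$ put
\[
\langle y',y\rangle=\sum_{g\in G,\ y'g=y}[g]\in\mathscr D(G).
\]
The sum has at most one term in each coset $gK$. For fixed $y$, the pairing extends to a $D(G)$-linear map $D\otimes M\to\mathscr D(G)$: it is the transpose of the map sending a compactly supported function $f$ on $G$ to the function $y'\mapsto\sum_{y'g=y}f(g)$. We have $\langle y',yg\rangle=\langle y',y\rangle[g]$. We also have $\langle\check\phi y',y\rangle=\langle y',\phi y\rangle$, since a double coset and its inverse define transposed correspondences on $Y$ that commute with $G$.

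Now restrict the distributions to $K$. Representatives of $Y/K$ form a basis of $\OO[[Y]]$, and they are sent to the dual basis. This gives the isomorphism. Its equivariance properties hold on Dirac measures, and hence everywhere by density.
\end{proof}

In particular the involution extends to $\TT$ and identifies $\mathfrak X_\fm$ with $\mathfrak X_{\check\fm}$. The representation $\rho_{\check\lambda}$ is a twist of the dual of $\rho_\lambda$, so $\check\lambda$ is non-Eisenstein if $\lambda$ is.

\subsection{An involution of the eigenvariety}

Let $J_B$ be Emerton's Jacquet functor, $\delta_B$ the modulus character of $B$, and $\widehat T$ the rigid space of characters of $T$. We use two standard facts.

First, for generic $\delta$,
\begin{equation}\label{eq:adj}
\Hom_G(\Sigma(\delta),\Pi(\lambda)_\an)\cong\Hom_T(\delta\theta\delta_B,J_B(\Pi(\lambda)_\an)).
\end{equation}
This is Emerton's adjunction formula \cite[Theorem 0.13]{Em3}. Its balancedness condition is automatic here because the Verma module is simple.

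Second, let $\fm$ be non-Eisenstein. The pairs $(\lambda,\chi)$ such that $\chi$ occurs in $J_B(\Pi(\lambda)_\an)$, over finite extensions of $L$, are the points of a closed analytic subspace $\mathscr X_\fm\subset\mathfrak X_\fm\times\widehat T$, the eigenvariety \cite[\S2.3]{Em4}. The classical points, which are those arising from locally algebraic vectors, are Zariski dense in $\mathscr X_\fm$. This follows from \cite[Proposition 4.2.36, Theorem 4.4.5]{Em2} by the argument of \cite[\S6.4]{Ch}; see also \cite[\S3]{BHS}.

\begin{prop}\label{prop:involution}
Let $\lambda$ be non-Eisenstein and $\delta$ generic. If $\Sigma(\delta)$ embeds in $\Pi(\lambda)_\an$, then $\Sigma(\check\delta)$ embeds in $\Pi(\check\lambda)_\an$.
\end{prop}

\begin{proof}
The involution $\chi\mapsto\check\chi=(\chi_3^{-1},\chi_2^{-1},\chi_1^{-1})$ fixes $\theta\delta_B$. By (\ref{eq:adj}) it suffices to show that $(\lambda,\chi)\mapsto(\check\lambda,\check\chi)$ maps $\mathscr X_\fm$ into $\mathscr X_{\check\fm}$. We may check this on classical points.

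At such a point $\chi=\psi\mu$, where $\mu$ is the highest weight of $V$ and $\psi$ occurs in the smooth Jacquet module $(\pi_v)_N$. The contragredient $\pi^\vee$ is automorphic, has eigenvalues $\check\lambda$, and contributes $\pi_v^\vee\otimes V^\vee$ to $\tPi$. The highest weight of $V^\vee$ is $\check\mu$. By Casselman's pairing, $(\pi_v^\vee)_N$ is dual to $(\pi_v)_{\overline N}$, so it contains $\check\psi$.
\end{proof}

\section{Construction of the six constituents}

\subsection{The subrepresentation $\mathcal V(\delta)$}

For a character $\eta$ of $T$, put $\SH(\eta)=\Hom_I(A_h,\tPi_\an)$, with $A_h$ as in \S\ref{ss:U}. An $I$-map from a locally analytic representation to $\tPi_\an$ is the same as a tuple of continuous linear forms, one for each $I$-orbit in $Y$. So $\SH(\eta)$ is a finite sum of copies of the Banach space $A_h^*$. The operator $U_{t_0}$ on it is compact, because the inclusion $A_h\to A_{h+1}$ is compact.

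\begin{prop}\label{prop:simple}
Let $\delta$ be generic, and let $\iota:\Sigma(\delta)\to\Pi(\lambda)_\an$ be an embedding. For each simple reflection $s$, the representation $\Sigma(s\delta)$ embeds in $\Pi(\lambda)_\an/\iota(\Sigma(\delta))$.
\end{prop}

\begin{proof}
Put $\eta=s\delta$, take $\SE$ as in Proposition \ref{prop:ext}, and form the pushout
\[
X=(\tPi_\an\oplus\SE)/\{(-\iota(f),f):f\in\Sigma(\delta)\}.
\]
It is an extension of $\Sigma(\eta)$ by $\tPi_\an$. Letting $\TT^{\mathrm{abs}}$ act on $\SE$ through $\lambda$, we obtain an action on $X$. The $\lambda$-eigenspace $X(\lambda)$ is the image of $\Pi(\lambda)_\an\oplus\SE$, so there is an exact sequence
\begin{equation}\label{eq:pushout}
0\longrightarrow\SE\longrightarrow X(\lambda)\longrightarrow\Pi(\lambda)_\an/\iota(\Sigma(\delta))\longrightarrow0 .
\end{equation}

By the Hahn--Banach theorem, $\iota$ extends to an $I$-map $\SE\to\tPi_\an$. Hence $X\to\Sigma(\eta)$ has an $I$-equivariant section. Let $j_0$ be its restriction to $A_h$. The commuting operators $U_{t_i}-1$, for $i=1,2,3$, and $\phi-\lambda(\phi)$, for $\phi\in\TT^{\mathrm{abs}}$, all send $j_0$ into $\SH(\eta)$. They therefore preserve the Banach space
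\[
\SH'=\SH(\eta)\oplus Lj_0\subset\Hom_I(A_h,X),
\]
and they act by zero on the line $\SH'/\SH(\eta)$.

The operator $U_{t_0}$ is compact on $\SH'$. By Riesz theory \cite{Se}, its generalized eigenspace for the eigenvalue $1$ is finite-dimensional and has a stable complement on which $U_{t_0}-1$ is invertible. This generalized eigenspace therefore maps onto $\SH'/\SH(\eta)$. Being finite-dimensional, it contains a nonzero vector $j$ killed by all the operators above.

By Lemma \ref{lem:frob}, $j$ extends to a nonzero $G$-map $\Sigma(\eta)\to X(\lambda)$. By Proposition \ref{prop:ext}, its image is not contained in $\SE$. Composing with the projection in (\ref{eq:pushout}) gives a nonzero map of admissible representations. It is a closed embedding because $\Sigma(\eta)$ is irreducible.
\end{proof}

Since $\Sigma(s_1\delta)$ and $\Sigma(s_2\delta)$ are irreducible and not isomorphic, we obtain:

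\begin{cor}\label{cor:V}
If $\delta$ is generic and $\Sigma(\delta)$ embeds in $\Pi(\lambda)_\an$, then $\Pi(\lambda)_\an$ has a subrepresentation $\mathcal V(\delta)$ that sits in the exact sequence $(\ref{eq:V})$.
\end{cor}

\subsection{An isomorphism}

We work with finitely generated $\Lambda_L$-modules with $G$-action, that is, with duals of admissible Banach representations. Let $\mathscr C(\lambda)$ be the smallest class of these that contains $\Pi(\lambda)^*$ and is stable under subquotients and extensions.

Since $M$ is Noetherian, we can choose $\phi_1,\dots,\phi_e\in\ker\lambda$ such that
\[
\sum\phi_iM=(\ker\lambda)M\qquad\text{and}\qquad\sum\check\phi_iM=(\ker\check\lambda)M .
\]
Let $C^\bullet$ be the cohomological Koszul complex of $\phi_1,\dots,\phi_e$ on $M$. Let $\check C_\bullet$ be the homological Koszul complex of $\check\phi_1,\dots,\check\phi_e$ on $M$. Thus $H_0(\check C_\bullet)=\Pi(\check\lambda)^*$.

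\begin{lem}\label{lem:koszul}
For all $j$, one has $H^j(C^\bullet)\in\mathscr C(\lambda)$ and $H_j(\check C_\bullet)\in\mathscr C(\check\lambda)$.
\end{lem}

\begin{proof}
The two statements have the same proof, so we treat the first. Regard $M$ as a module over the Noetherian ring $\Lambda_L[Y_1,\dots,Y_e]$, where the central variable $Y_i$ acts by $\phi_i$. Put $\fa=(Y_1,\dots,Y_e)$. Each $\fa^nM/\fa^{n+1}M$ is a $G$-equivariant quotient of a finite sum of copies of $M/\fa M=\Pi(\lambda)^*$. So $C^j/\fa^nC^j$ lies in $\mathscr C(\lambda)$ for all $n$.

Let $Z^j\supset B^j$ be the cocycles and coboundaries in $C^j$. The Artin--Rees lemma for ideals generated by central elements gives $Z^j\cap\fa^nC^j\subset\fa Z^j$ for $n$ large. Since $\fa$ kills Koszul cohomology, $\fa Z^j\subset B^j$. Hence $Z^j/B^j$ is a subquotient of $C^j/\fa^nC^j$.
\end{proof}

\begin{prop}\label{prop:iso}
Let $\lambda$ be non-Eisenstein, and put $H=H^6(C^\bullet)$. There is an isomorphism $\Ext^6_{\Lambda_L}(\Pi(\check\lambda)^*,\Lambda_L)\cong H$ whose extension of scalars
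\[
\RE^6((\Pi(\check\lambda)_\an)^*)\cong D\otimes_{\Lambda_L}H
\]
is $G$-equivariant.
\end{prop}

\begin{proof}
The terms of $\check C_\bullet$ are free over $\Lambda_L$, and $\Hom_{\Lambda_L}(\check C_\bullet,\Lambda_L)\cong C^\bullet$ by Lemma \ref{lem:selfdual}. So there is a spectral sequence
\[
\Ext^q_{\Lambda_L}(H_j(\check C_\bullet),\Lambda_L)\Longrightarrow H^{q+j}(C^\bullet).
\]
By Propositions \ref{prop:inf} and \ref{prop:codim}, $D\otimes\Pi(\check\lambda)^*$ has codimension $\geq6$. By Lemma \ref{lem:koszul} and Proposition \ref{prop:ST}(iii), so does every $D\otimes H_j(\check C_\bullet)$. Hence all terms with $q<6$ vanish, and in total degree $6$ the spectral sequence gives the asserted isomorphism.

By flatness, the extension of scalars of this spectral sequence is the spectral sequence of $\Ext_{D(G)}(-,\mathscr D(G))$ for the complex $D\otimes\check C_\bullet$. The latter is $G$-equivariant. By Lemma \ref{lem:selfdual}, so is the identification of its abutment with $D\otimes H^\bullet(C^\bullet)$.
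\end{proof}

\subsection{Proof of the conjecture}

\begin{thm}\label{thm:main}
Let $\lambda$ be non-Eisenstein and $\delta$ generic. If $\Sigma(\delta)$ embeds in $\Pi(\lambda)_\an$, then $\Sigma(w\delta)$ is a subquotient of $\Pi(\lambda)_\an$ for every $w\in S_3$.
\end{thm}

\begin{proof}
Corollary \ref{cor:V} takes care of the orderings
\[
(\delta_1,\delta_2,\delta_3),\qquad(\delta_2,\delta_1,\delta_3),\qquad(\delta_1,\delta_3,\delta_2).
\]
By Proposition \ref{prop:involution} and the same corollary, $\Pi(\check\lambda)_\an$ contains $\mathcal V(\check\delta)$. The kernel of the surjection $(\Pi(\check\lambda)_\an)^*\to\mathcal V(\check\delta)^*$ has codimension $\geq6$, by Propositions \ref{prop:inf}, \ref{prop:codim} and \ref{prop:ST}(iii). So $\RE^5$ vanishes on it, and the long exact sequence together with Proposition \ref{prop:iso} gives an injection of coadmissible $D(G)$-modules
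\begin{equation}\label{eq:final}
\RE^6(\mathcal V(\check\delta)^*)\hookrightarrow\RE^6((\Pi(\check\lambda)_\an)^*)\cong D\otimes H .
\end{equation}

The constituents of $\mathcal V(\check\delta)$ have parameters
\[
(\delta_3^{-1},\delta_2^{-1},\delta_1^{-1}),\qquad(\delta_2^{-1},\delta_3^{-1},\delta_1^{-1}),\qquad(\delta_3^{-1},\delta_1^{-1},\delta_2^{-1}).
\]
By Proposition \ref{prop:ST}(iv), the source of (\ref{eq:final}) is therefore a successive extension of the simple modules
\[
\Sigma(\delta_3,\delta_2,\delta_1)^*,\qquad\Sigma(\delta_2,\delta_3,\delta_1)^*,\qquad\Sigma(\delta_3,\delta_1,\delta_2)^* .
\]
By Lemma \ref{lem:koszul}, $H$ lies in $\mathscr C(\lambda)$, so every simple coadmissible subquotient of $D\otimes H$ is a subquotient of $(\Pi(\lambda)_\an)^*$. This gives the remaining three orderings.
\end{proof}

\subsection{Ordinary eigenspaces and reduction modulo $p$}

If $\eta$ is unitary, then $\hS(\eta)$ is admissible and unitary, and $\hS(\eta)_\an=\Sigma(\eta)$. Moreover, $\hS(\eta)$ is the universal unitary completion of $\Sigma(\eta)$ \cite[Proposition 3.1]{BH2}. Hence, for an admissible unitary representation $\Pi$, every map $\Sigma(\eta)\to\Pi_\an$ extends to a map $\hS(\eta)\to\Pi$. By faithful flatness, the extension is injective (resp.\ bijective) if the original map is.

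\begin{thm}\label{thm:banach}
In the situation of Theorem \ref{thm:main}, suppose that $\delta$ is unitary. Then $\hS(w\delta)$ is a subquotient of $\Pi(\lambda)$ for every $w\in S_3$.
\end{thm}

\begin{proof}
Apply the preceding observation first to $\Pi(\lambda)$ and then to $\Pi(\lambda)/\hS(\delta)$. We find that $\mathcal V(\delta)$ is the space of locally analytic vectors of a subrepresentation $\widehat{\mathcal V}(\delta)\subset\Pi(\lambda)$ with constituents $\hS(\delta)$, $\hS(s_1\delta)$ and $\hS(s_2\delta)$. In the same way we obtain $\widehat{\mathcal V}(\check\delta)\subset\Pi(\check\lambda)$.

Dualize a composition series of $\widehat{\mathcal V}(\check\delta)$ and apply $\Ext^6_{\Lambda_L}(-,\Lambda_L)$. As in (\ref{eq:final}), this gives $\Lambda_L$-submodules $0=P_0\subset P_1\subset P_2\subset P_3\subset H$ such that each $D\otimes P_i$ is stable under $G$. By faithful flatness $P_i=H\cap(D\otimes P_i)$, so $P_i$ is stable under $G$ as well.

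Since $H$ is a subquotient of a finite sum of copies of $M$, each $P_i/P_{i-1}$ is dual to an admissible unitary representation. The locally analytic vectors of these three representations are the last three $\Sigma(w\delta)$ in the proof of Theorem \ref{thm:main}. So the representations are the corresponding $\hS(w\delta)$. They are irreducible and their duals lie in $\mathscr C(\lambda)$, so they are subquotients of $\Pi(\lambda)$.
\end{proof}

\begin{thm}\label{thm:modp}
Let $\bar\lambda:\TT^{\mathrm{abs}}\to\overline{\mathbb F}_p$ be non-Eisenstein, and let $\pi\subset\mathscr C^0(Y,\overline{\mathbb F}_p)$ be its eigenspace. If there is a nonzero $G$-map $\overline\Sigma(\bar\delta)\to\pi$, then for every $w\in S_3$ all irreducible subquotients of $\overline\Sigma(w\bar\delta)$ are subquotients of $\pi$.
\end{thm}

\begin{proof}
We first lift $(\bar\lambda,\bar\delta)$ by Hida's method. The vector $1_{N_0}$ generates $\overline\Sigma(\bar\delta)$. So its image in $\pi$ is nonzero, and after enlarging $L$ we may assume that $\bar\lambda$, $\bar\delta$ and the given map are defined over $k$. Choose a generic unitary character $\eta$ lifting $\bar\delta$, and let $A_h^\circ$ be the unit ball of $A_h\subset\Sigma(\eta)$.

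The lattice $\SH^\circ=\Hom_I(A_h^\circ,\mathscr C^0(Y,\OO))$ in $\SH(\eta)$ is stable under $\TT^{\mathrm{abs}}$ and the $U_t$. Its reduction modulo $\varpi$ is $\Hom_I(A_h^\circ,\mathscr C^0(Y,k))$. The composite $A_h^\circ\to\overline\Sigma(\bar\delta)\to\pi$ is a nonzero element of this reduction. It is fixed by the $U_t$ and has Hecke eigenvalues $\bar\lambda$.

Since $U_{t_0}$ is compact, $\lim_nU_{t_0}^{n!}$ is a projector onto a finite free direct summand of $\SH^\circ$, whose reduction contains this element. After enlarging $L$ again, the Deligne--Serre lifting lemma gives a common eigenvector in this summand. Its Hecke eigenvalues $\lambda$ lift $\bar\lambda$, and its $U_{t_i}$-eigenvalues reduce to $1$. Twisting $\eta$ by an unramified character does not change $A_h$ as a representation of $I$, and it rescales the $U_{t_i}$. So for a suitable unitary twist $\delta$ of $\eta$, which still lifts $\bar\delta$, these three eigenvalues equal $1$. Lemma \ref{lem:frob} then gives an embedding $\Sigma(\delta)\to\Pi(\lambda)_\an$.

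By Theorem \ref{thm:banach}, $\hS(w\delta)$ is a subquotient of $\Pi(\lambda)$. The reduction of the lattice $\Pi(\lambda)\cap\mathscr C^0(Y,\OO)$ embeds in $\pi$. This lattice induces an open bounded invariant lattice $\Theta\subset\hS(w\delta)$, and $\Theta\otimes\overline{\mathbb F}_p$ is a subquotient of $\pi$. Finally, $\Theta$ is commensurable with the lattice of $\OO$-valued functions in $\hS(w\delta)$. So $\Theta\otimes\overline{\mathbb F}_p$ has the same irreducible subquotients as $\overline\Sigma(w\bar\delta)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J.~Bergdall, P.~Chojecki, \emph{An adjunction formula for the Emerton--Jacquet functor}, Israel J. Math. 223 (2018).

\bibitem{BHS} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

\bibitem{BH1} C.~Breuil, F.~Herzig, \emph{Ordinary representations of $G(\Qp)$ and fundamental algebraic representations}, Duke Math. J. 164 (2015).

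\bibitem{BH2} C.~Breuil, F.~Herzig, \emph{Towards the finite slope part for $\GL_n$}, Int. Math. Res. Not. (2020); arXiv:1806.02695.

\bibitem{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc.

\bibitem{Ch} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. reine angew. Math. 570 (2004).

\bibitem{CH} G.~Chenevier, M.~Harris, \emph{Construction of automorphic Galois representations, II}, Cambridge J. Math. 1 (2013).

\bibitem{Co1} P.~Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Qp)$: vecteurs localement analytiques}, in Automorphic forms and Galois representations, vol.~1, Cambridge Univ. Press, 2014.

\bibitem{Co2} P.~Colmez, \emph{Repr\'esentations localement analytiques de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Represent. Theory 20 (2016).

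\bibitem{DPS1} G.~Dospinescu, V.~Pa\v{s}k\={u}nas, B.~Schraen, \emph{Infinitesimal characters in arithmetic families of Galois representations}, arXiv:2012.01041.

\bibitem{DPS2} G.~Dospinescu, V.~Pa\v{s}k\={u}nas, B.~Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. reine angew. Math. 801 (2023); arXiv:2201.12922.

\bibitem{Em1} M.~Emerton, \emph{A local-global compatibility conjecture in the $p$-adic Langlands programme for $\GL_{2/\mathbb Q}$}, Pure Appl. Math. Q. 2 (2006).

\bibitem{Em2} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem{Em3} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups II. The relation to parabolic induction}, preprint.

\bibitem{Em4} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

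\bibitem{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{HW} Y.~Hu, H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Cambridge J. Math. 10 (2022).

\bibitem{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem{Ko} J.~Kohlhaase, \emph{The cohomology of locally analytic representations}, J. reine angew. Math. 651 (2011).

\bibitem{KS} J.~Kohlhaase, B.~Schraen, \emph{Homological vanishing theorems for locally analytic representations}, Math. Ann. 353 (2012).

\bibitem{Liu} R.~Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).

\bibitem{LXZ} R.~Liu, B.~Xie, Y.~Zhang, \emph{Locally analytic vectors of unitary principal series of $\GL_2(\Qp)$}, Ann. Sci. \'Ecole Norm. Sup. 45 (2012); arXiv:1103.2543.

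\bibitem{OS} S.~Orlik, M.~Strauch, \emph{On the irreducibility of locally analytic principal series representations}, Represent. Theory 14 (2010).

\bibitem{Ro} J.~Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123, 1990.

\bibitem{ST1} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem{ST2} P.~Schneider, J.~Teitelbaum, \emph{Duality for admissible locally analytic representations}, Represent. Theory 9 (2005).

\bibitem{Sen} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).

\bibitem{Se} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).

\bibitem{So} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.

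\end{thebibliography}
\end{document}
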